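\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\M}{\mathfrak M}
\newcommand{\La}{\mathfrak L}
\newcommand{\E}{\mathcal E}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\wt}{\operatorname{wt}}
\numberwithin{equation}{section}
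\title{Lagrangian Construction of Kac--Moody Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the Lagrangian constructions of Nakajima and Lusztig to Lie superalgebras with isotropic roots. To a quiver with a sequence of parities at each vertex we attach rationally smooth mixed quiver varieties, on which the moment map vanishes on the even steps of a flag and is nilpotent on the odd steps. Convolution of Lagrangian cycles gives an action of a Kac--Moody superalgebra, and the top homology of the regular fibers gives irreducible highest weight modules. This covers $\gl_{m|n}$, $\mathfrak{osp}_{2m|2n}$ for $m\ge2$, and all symmetric Borcherds superalgebras whose even simple roots are real and whose odd simple roots are isotropic. For the last family, we obtain a basis of the negative half from nilpotent varieties in which the preprojective relation is dropped at the odd vertices. We also prove the conjecture of Douglass and R\"ohrle on generalized Steinberg varieties for every reductive group.
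\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Ginzburg \cite{Gin} obtained the Schur algebras and their simple modules from Lagrangian cycles on Steinberg varieties of partial flags. This became a general theory once flags were replaced by quivers. For a symmetric Kac--Moody algebra, the components of Lusztig's nilpotent variety index a basis of the negative half of the enveloping algebra \cite{Lus91,KS,Lus00}. Nakajima \cite{N94,N98} built every integrable highest weight module on the top homology of Lagrangian subvarieties of quiver varieties.

Yang \cite{Yang} has recently found the counterpart of Ginzburg's theorem for $\gl_{m|n}$, using operators that act by zero on the even steps of a flag and nilpotently on the odd steps. To our knowledge, the theorems of Lusztig and Nakajima have had no counterpart in the presence of isotropic roots. The varieties of Rim\'anyi and Rozansky \cite{RR} belong to type~A, and the Hall algebras of \cite{VV} are built from critical loci and produce loop algebras. Neither gives bases of Lagrangian components. Canonical bases of the negative half that descend to irreducible modules have been studied in \cite{CHW,DG}, mainly for $\gl_{m|1}$.

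\subsubsection{Overview}
We supply these counterparts for a large class of superalgebras. The principle is that a vertex of a quiver becomes odd and isotropic when its moment map is allowed to be nilpotent instead of zero. The one-vertex quiver gives back the construction of \cite{Yang}. Other quivers give orthosymplectic superalgebras and infinite-dimensional superalgebras of indefinite type.

Three earlier ideas enter the proof. The first is the description of partial resolutions through isotypic summands of the Springer sheaf, due to Borho and MacPherson \cite{BM} and applied to Schur superalgebras in \cite{Yang}. The second is the use of partial resolutions of quiver varieties, as in \cite{N09,Let}. The third is super duality \cite{CLW,CKW}, which relates a superalgebra with a tail of type~A to an ordinary Kac--Moody algebra with an infinite tail. We use it in the following form: Nakajima's operators satisfy an identity between polynomial functors, and this identity can be evaluated on superspaces.

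\subsection{Super quivers and mixed quiver varieties}
Let $Q$ be a finite quiver without loops, with vertex set $I$. Let $a_{ij}$ be the number of arrows joining $i$ and $j$ in either direction. A \emph{super quiver} is $Q$ together with a nonempty sequence of parities $p_{i,1},\dots,p_{i,\ell_i}\in\{0,1\}$ at each vertex, called the \emph{leg} at $i$. Let $\V_i\simeq\C^{m_i|n_i}$ be the superspace with basis $u_{i,1},\dots,u_{i,\ell_i}$ of these parities.

Let $\mathfrak h^*$ have basis $\omega_i,\beta_i,\varepsilon_{i,k}$. Give it the symmetric form with
$$
(\omega_i,\beta_j)=\delta_{ij},\qquad(\beta_i,\beta_j)=\delta_{ij}-a_{ij},\qquad(\varepsilon_{i,k},\varepsilon_{i,k})=(-1)^{p_{i,k}},
$$
all other products being zero. The simple roots are
$$
\alpha_{i,0}=\beta_i-\varepsilon_{i,1},\qquad\alpha_{i,k}=\varepsilon_{i,k}-\varepsilon_{i,k+1}\quad(1\le k<\ell_i),
$$
where $\beta_i$ is even and $\varepsilon_{i,k}$ has parity $p_{i,k}$. Let $\widetilde\g$ be the Lie superalgebra generated by the even abelian subalgebra $\mathfrak h$ and by elements $e_j,f_j$ of weights $\pm\alpha_j$, where $j=(i,k)$. The relations are $[e_j,f_{j'}]=\delta_{jj'}h_j$, with $\lambda(h_j)=(\lambda,\alpha_j)$. The Kac--Moody superalgebra $\g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ is the quotient of $\widetilde\g$ by the largest ideal meeting $\mathfrak h$ trivially. The following Cartan matrices occur.
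\begin{enumerate}
\item[(a)] If $Q$ has type $A_1$ or $A_2$ and the legs are arbitrary, we get general linear superalgebras.
\item[(b)] If $Q$ has type $A_3$, with $\V_2=\C^{m|n}$ and $\V_1=\V_3=\C^{1|0}$, we get $\mathfrak{osp}_{2m+4|2n}$.
\item[(c)] If all $\ell_i=1$, we get every symmetric matrix with off-diagonal entries in $\mathbb Z_{\le0}$, diagonal entry $2$ at even vertices and diagonal entry $0$ at odd vertices.
\end{enumerate}

Fix an $I$-graded space $W$ of dimension $\bw$. For an $I$-graded space $V$ of dimension $\bv$, let $\mathbf M(\bv,\bw)$ be the space of triples $(B,a,b)$. Here $B$ is a representation of the double of $Q$ on $V$, and $a:W\to V$ and $b:V\to W$ are graded maps. The moment map for $G_\bv=\prod_i\mathrm{GL}(V_i)$ has components
$$
\mu_i=\sum_{h:\,\bullet\to i}\pm B_hB_{\bar h}+a_ib_i,
$$
with sign $+$ when $h$ is an arrow of $Q$. A triple is \emph{stable} if $\ker b$ contains no nonzero $B$-stable graded subspace.

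A \emph{type} is a family $\gamma=(\gamma_{i,k})_{1\le k\le\ell_i}$ of nonnegative integers. Put $v_i=\sum_k\gamma_{i,k}$ and
$$
\lambda_\bw=\sum_iw_i\omega_i,\qquad\wt(\gamma)=\lambda_\bw-\sum_iv_i\beta_i+\sum_{i,k}\gamma_{i,k}\varepsilon_{i,k}.
$$
The \emph{mixed quiver variety} $\M_\gamma$ is the quotient by $G_\bv$ of the variety of stable triples equipped with flags
$$
V_i=V_{i,0}\supset V_{i,1}\supset\dots\supset V_{i,\ell_i}=0,\qquad\dim V_{i,k-1}/V_{i,k}=\gamma_{i,k},
$$
subject to the condition
\begin{equation}\label{eq:mixed}
\begin{gathered}
\text{$\mu_i$ preserves the flag, and its action on $V_{i,k-1}/V_{i,k}$}\\
\text{is zero if $p_{i,k}=0$ and nilpotent if $p_{i,k}=1$.}
\end{gathered}
\end{equation}
Let $U_\gamma\subset\M_\gamma$ be the open set where the action on every odd step is regular nilpotent. Put
\begin{equation}\label{eq:dim}
d_\gamma=2\,\bv\cdot\bw+\sum_{i,j}a_{ij}v_iv_j-\sum_iv_i^2-\sum_{p_{i,k}=0}\gamma_{i,k}^2-\sum_{p_{i,k}=1}\gamma_{i,k}.
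\end{equation}
Adding zero representations gives closed embeddings between the affine quotients $\mathbf M(\bv,\bw)/\!/G_\bv$. Let $\M_0$ be their union and $\pi_\gamma:\M_\gamma\to\M_0$ the natural map. Set
$$
\La_\gamma=\pi_\gamma^{-1}(0),\qquad Z_{\gamma,\gamma'}=\M_\gamma\times_{\M_0}\M_{\gamma'},\qquad\mathbb S_{\gamma,\gamma'}=H^{\BM}_{d_\gamma+d_{\gamma'}}(Z_{\gamma,\gamma'}).
$$
Let $\mathbb S$ be the convolution superalgebra of column-finite matrices with entries in the $\mathbb S_{\gamma,\gamma'}$. The type $\gamma$ has parity $\sum p_{i,k}\gamma_{i,k}$, and $1_\gamma$ denotes the class of the diagonal of $\M_\gamma$.

If $\wt(\gamma')=\wt(\gamma)-\alpha_j$, the \emph{Hecke correspondence} $\mathfrak P_j\subset Z_{\gamma,\gamma'}$ is the set of pairs for which there is an embedding $V\subset V'$ compatible with $B,a,b$ and with the flags.

\subsection{Main results}
Call the super quiver \emph{classical} if attaching chains of any length to the vertices with $\V_i\ne\C^{1|0}$ always produces a union of Dynkin diagrams. The families (a) and (b) are classical.

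\begin{introthm}[Proposition~\ref{prop:lagr}, Theorems~\ref{thm:action} and~\ref{thm:fibers}]\label{A}
For every super quiver the following hold.
\begin{enumerate}
\item The variety $\M_\gamma$ is empty or rationally smooth of pure dimension $d_\gamma$. The map $\pi_\gamma$ is projective, and $\dim Z_{\gamma,\gamma'}\le(d_\gamma+d_{\gamma'})/2$. In particular $\pi_\gamma$ is semismall.
\item The set $U_\gamma$ is dense and symplectic, $\La_\gamma\cap U_\gamma$ is Lagrangian, and $\dim(\La_\gamma\setminus U_\gamma)<d_\gamma/2$.
\item There is a homomorphism of superalgebras $\Psi:U(\g)\to\mathbb S$. It sends $h\in\mathfrak h$ to $\sum_\gamma\wt(\gamma)(h)1_\gamma$, and it sends $e_j$ and $f_j$ to cycles supported on the Hecke correspondences $\mathfrak P_j$ and their transposes.
\item If the super quiver is classical, then $\mathbb S_{\gamma,\gamma'}=1_\gamma\Psi(U(\g))1_{\gamma'}$ for all $\gamma,\gamma'$.
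\end{enumerate}
\end{introthm}

A point $x\in\M_0$ is \emph{regular} if it is represented by a stable triple such that $\im a$ generates $V$ under $B$ and all $\mu_i$ are nilpotent. Let $\nu^i$ be the transpose of the Jordan type of $\mu_i$. Let $o_x$ be the number \eqref{eq:dim} computed for the type $\nu=(\nu^i)$ with all parities even. The point $0$ is regular, with $V=0$ and $o_0=0$. We write $S^\kappa$ for the Schur functor of a partition $\kappa$.

\begin{introthm}[Theorem~\ref{thm:fibers}]\label{B}
For regular $x$, the $\g$-module
$$
L_x=\bigoplus_\gamma H^{\BM}_{d_\gamma-o_x}\bigl(\pi_\gamma^{-1}(x)\bigr)
$$
is nonzero if and only if $\nu^i_{m_i+1}\le n_i$ for all $i$. It is then an irreducible highest weight module, and its highest weight vector generates $\bigotimes_iS^{\nu^i}(\V_i)$ under $\prod_i\gl(\V_i)$. In particular,
$$
\bigoplus_\gamma H^{\BM}_{d_\gamma}(\La_\gamma)\simeq L(\lambda_\bw).
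$$
The multiplicity of the weight $\wt(\gamma)$ in $L(\lambda_\bw)$ is the number of irreducible components of $\La_\gamma$ that meet $U_\gamma$.
\end{introthm}

In case (c), the $\lambda_\bw$ run through all weights with $(\lambda,\alpha_j)\in\mathbb N$ for every $j$, up to characters of $\g$. In case (b), we obtain for instance the two halves of the oscillator representation.

Next let $\Lambda_\gamma$ be the variety of nilpotent representations $B$ of the double quiver on $V$, equipped with flags that satisfy \eqref{eq:mixed} for $a=b=0$. Put
$$
\delta_\gamma=\tfrac12d_\gamma-\bv\cdot\bw+\dim G_\bv,\qquad\mathbb U=U(\mathfrak n^-)\Big/\sum_{i,\,k\ge1}U(\mathfrak n^-)f_{i,k}.
$$
The number $\delta_\gamma$ does not depend on $\bw$. In case (c) we have $\gamma=\bv$ and $\mathbb U=U(\mathfrak n^-)$, and
$$
\Lambda_\bv=\{B\text{ nilpotent}\mid\mu_i(B)=0\text{ for all even }i\},\qquad\delta_\bv=\dim\operatorname{Rep}(Q,\bv)+\sum_{i\text{ odd}}\binom{v_i}2.
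$$

\begin{introthm}[Section~\ref{sec:half}]\label{C}
\begin{enumerate}
\item One has $\dim\Lambda_\gamma\le\delta_\gamma$. A component has dimension $\delta_\gamma$ if and only if $\mu$ is generically regular on every odd step.
\item The components $C$ of dimension $\delta_\gamma$ index a basis $\{b_C\}$ of the weight space of $\mathbb U$ of weight $\wt(\gamma)-\lambda_\bw$, with the following property for every $\bw$. If the socle of a general member of $C$ has dimension vector at most $\bw$, then $\mathbb U\to L(\lambda_\bw)$ sends $b_C$ to the class of the corresponding component of $\La_\gamma$. Otherwise it sends $b_C$ to zero.
\end{enumerate}
\end{introthm}

Thus a single basis of $\mathbb U$ descends to bases of all the modules $L(\lambda_\bw)$.

Finally, let $G$ be a connected reductive group with Weyl group $\mathcal W$. For $s=1,2$, let $P_s$ be a parabolic subgroup with nilradical $\mathfrak n_s$, and let $\mathcal O_s$ be a nilpotent orbit of its Levi subgroup. Put $\E_s=G\times^{P_s}(\overline{\mathcal O}_s+\mathfrak n_s)$. The \emph{generalized Steinberg variety} is $X=\E_1\times_{\operatorname{Lie}G}\E_2$. Let $\phi_s\in\Q\mathcal W_{P_s}$ be a primitive idempotent affording the Springer representation of $\mathcal O_s$ with its trivial local system.

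\begin{introthm}[Section~\ref{sec:DR}]\label{D}
There is an isomorphism $H^{\BM}_{\dim\E_1+\dim\E_2}(X;\Q)\simeq\phi_1\,\Q\mathcal W\,\phi_2$.
\end{introthm}

This is \cite[Conjecture~3.19]{DR09}. It was proved in \cite{DR08} when both orbits are zero or both are regular, and in \cite{Yang} for $\mathrm{GL}_r$ when they are products of zero and regular orbits.

\subsection{Conventions and organization}
Varieties are complex and reduced. Coefficients are complex, except in Section~\ref{sec:DR}. A class on $Z_{\gamma,\gamma'}$ acts from $\gamma'$ to $\gamma$. We drop the index $i$ from $u_{i,k}$, $p_{i,k}$ and $\gamma_{i,k}$ when it is clear.

Section~\ref{sec:geom} describes the geometry of $\M_\gamma$, and Section~\ref{sec:constr} constructs the Chevalley generators. Section~\ref{sec:hw} treats irreducibility and surjectivity, and Section~\ref{sec:half} treats the nilpotent varieties. Section~\ref{sec:DR} is independent of the rest.

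\subsection{Further work}
Our modules are polynomial for each $\gl(\V_i)$. The method does not reach the modules of $\gl_{m|n}$ that lack this property, such as the adjoint representation. It also does not apply to affine $\gl_{m|n}$, where the odd steps lie on a cycle and not on a leg. We do not address the equivariant K-theory proposed in \cite{Yang}.

\section{Mixed quiver varieties}\label{sec:geom}

\subsection{Generalized Springer maps}
Write $\gl_\bv=\operatorname{Lie}G_\bv$. Let $\E_\gamma$ be the variety of pairs consisting of $y\in\gl_\bv$ and flags of type $\gamma$ that satisfy \eqref{eq:mixed} with $y_i$ in place of $\mu_i$. It is a bundle over a flag variety, whose fiber is the product of a nilradical with the nilpotent cones of the odd steps. Nilpotent cones are rationally smooth \cite[2.3]{BM}. Hence $\E_\gamma$ is rationally smooth, of dimension
$$
\sum_iv_i^2-\sum_{p_{i,k}=0}\gamma_{i,k}^2-\sum_{p_{i,k}=1}\gamma_{i,k}.
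$$

The group $G_\bv$ acts freely on the stable locus $\mathbf M^{\rm st}$, so $\mu$ is smooth there. The variety $X_\bv=\mathbf M^{\rm st}/G_\bv$ is smooth and projective over $\mathbf M/\!/G_\bv$, and
\begin{equation}\label{eq:base}
\M_\gamma=X_\bv\times_{[\gl_\bv/G_\bv]}[\E_\gamma/G_\bv].
\end{equation}
Therefore $\M_\gamma$ is rationally smooth of pure dimension $\dim\mathbf M-2\dim G_\bv+\dim\E_\gamma=d_\gamma$, and $\pi_\gamma$ is projective. Inserting steps of size zero does not change $\M_\gamma$.

\subsection{Comparison with Nakajima's varieties}
\begin{lemma}\label{lem:even}
If all parities are even, then $\M_\gamma$ is the Nakajima variety of the Dynkin diagram of $\g$, with spaces $V_{i,k}$ and framing $W_i$ at the vertex $(i,0)$. Nakajima's affine varieties embed in $\M_0$, and his regular points are regular in our sense. Conversely, a regular point is regular in his sense once the legs are long enough.
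\end{lemma}
\begin{proof}
Along a leg, Nakajima's data are maps $c_k:V_k\to V_{k-1}$ and $c'_k:V_{k-1}\to V_k$. For a suitable choice of signs, the equations are $\mu_i=c_1c'_1$ and $c'_kc_k=c_{k+1}c'_{k+1}$.

The spaces $\ker(c_1\cdots c_k)$ form a subrepresentation which is zero on $Q$. So stability forces all $c_k$ to be injective. The data on the leg then amount to a flag with $\mu_iV_{k-1}\subset V_k$. A $B$-stable subspace $S\subset\ker b$ is $\mu$-stable, so it extends along the legs by $S\cap V_k$. Hence the two stability conditions agree.

Functions on Nakajima's affine variety are generated by traces of cycles and by entries of paths from $W$ to $W$ \cite{Lus98}. By the equations, an excursion into a leg is a power of $\mu_i$, and a cycle inside a leg has trace zero. So these functions come from $\M_0$, which gives the embedding.

A point is regular in Nakajima's sense when it is stable and generated by $\im a$. On a leg this says that $V_k=\im\mu_i^k$, which proves the last two assertions.
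\end{proof}

We use the following results of Nakajima. Here $v_j=\dim V_j$ for $j=(i,k)$, and $w_j$ is the framing dimension at $j$.

\begin{theorem}\label{thm:Nak}
Suppose that all parities are even.
\begin{enumerate}
\item The variety $\M_\gamma$ is smooth and symplectic, and $\La_\gamma$ is Lagrangian \cite[Theorem~5.8]{N94}. The $\mathfrak P_j$ are smooth and Lagrangian, and $\dim Z_{\gamma,\gamma'}\le(d_\gamma+d_{\gamma'})/2$ \cite[Theorems~5.7, 7.2]{N98}.
\item Orient the Dynkin diagram. Let $f_j$ and $e_j$ act by the classes of $\mathfrak P_j$ and its transpose, with the respective signs
$$
(-1)^{\sum_{j'\to j}v_{j'}}\qquad\text{and}\qquad(-1)^{w_j+1+\sum_{j\to j'}v_{j'}}.
$$
This defines a homomorphism $U(\g)\to\mathbb S$, under which these generators act locally nilpotently \cite[Theorem~9.4]{N98}.
\item If $x$ is regular and $\nu^i$ has at most $\ell_i$ parts for every $i$, then $L_x$ is irreducible of highest weight $\wt(\nu)$ \cite[Theorem~10.2]{N98}.
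\item If the diagram is of finite type, then $\pi_{\gamma*}\C[d_\gamma]$ is a direct sum of the complexes $\IC$ of the regular strata with trivial local systems. The multiplicity space for the stratum of $x$ is $H^{\BM}_{d_\gamma-o_x}(\pi_\gamma^{-1}(x))$ \cite[Section~15.3]{N01}.
\end{enumerate}
\end{theorem}

The product of the two signs in (2) is the sign used in \cite{N98}. We distribute it by means of an orientation, as in \cite{Var,N01}, so that $[e_j,f_{j'}]=0$ for adjacent vertices. We orient the legs away from $Q$. The signs are then unchanged when the legs are lengthened, and the sign of $f_j$ does not depend on $\bw$.

\subsection{Lagrangian components}
\begin{proposition}\label{prop:lagr}
Parts (1) and (2) of Theorem~\ref{A} hold.
\end{proposition}
\begin{proof}
Let $\hat\gamma$ be obtained from $\gamma$ by replacing each odd step of size $c$ by $c$ even steps of size one. Then $d_{\hat\gamma}=d_\gamma$. Forgetting the new subspaces gives a projective surjection $\sigma:\M_{\hat\gamma}\to\M_\gamma$ over $\M_0$, whose fibers are products of Springer fibers. It is an isomorphism over $U_\gamma$, and its other fibers have positive dimension. The set $U_\gamma$ is dense by \eqref{eq:base}.

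Now $\M_{\hat\gamma}$ is a Nakajima variety, $\sigma^{-1}(\La_\gamma)=\La_{\hat\gamma}$, and $Z_{\hat\gamma,\hat\gamma'}$ surjects onto $Z_{\gamma,\gamma'}$. The remaining assertions follow from Theorem~\ref{thm:Nak}(1).
\end{proof}

\begin{example}
Let $Q$ have one vertex, with $\dim W=r$ and parities $(0^{m-1},1^n)$. Then $b$ is injective, and $x=ba$ preserves the flag $W\supset V_0\supset V_1\supset\cdots$. After transposition, $\M_\gamma$ becomes the space $E_{\lambda|\mu}$ of \cite{Yang}. In this case Theorems~\ref{A} and~\ref{B} recover the construction of $\gl_{m|n}$ and its polynomial representations given there.
\end{example}

\section{Lagrangian construction of the superalgebra}\label{sec:constr}

\subsection{The convolution algebra}
Put $K_\gamma=\pi_{\gamma*}\C[d_\gamma]$. By rational smoothness,
\begin{equation}\label{eq:Hom}
\mathbb S_{\gamma,\gamma'}\simeq\Hom(K_{\gamma'},K_\gamma),\qquad H^{\BM}_{d_\gamma-k}(\pi_\gamma^{-1}(x))\simeq H^k(i_x^!K_\gamma),
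\end{equation}
and convolution corresponds to composition. See \cite[Section~8.6]{CG} for smooth spaces. The proof for rationally smooth spaces in \cite[Appendix~A]{Yang} uses only properness and the orientation, so it applies here. By semismallness and the decomposition theorem, $K_\gamma$ is a semisimple perverse sheaf.

\subsection{Realization of the idempotents}
Write $\E_\bv$, $\M_\bv$ and $K_\bv$ for the objects attached to complete flags with all steps even. The group $\mathfrak S_\bv=\prod_i\mathfrak S_{v_i}$ acts on the Springer sheaf of $\gl_\bv$. We normalize this action so that a simple reflection $s$ acts by $-1-[Z_s]$, where $Z_s$ is the corresponding component of the Steinberg variety. Pulling back to $X_\bv$ and pushing forward to $\M_0$ gives an action on $K_\bv$.

Let $\chi_\gamma$ be the character of the Young subgroup $\prod_{i,k}\mathfrak S_{\gamma_{i,k}}$ which is trivial on the even steps and is the sign on the odd steps. Let $e_\gamma$ be its idempotent. The next lemma is a relative form of the projectors in \cite[Section~3]{Yang}.

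\begin{lemma}\label{lem:idem}
There are morphisms $\mathsf I_\gamma:K_\gamma\to K_\bv$ and $\mathsf P_\gamma:K_\bv\to K_\gamma$ with $\mathsf P_\gamma\mathsf I_\gamma=1$ and $\mathsf I_\gamma\mathsf P_\gamma=e_\gamma$. They are induced by morphisms of $G_\bv$-equivariant sheaves on $\gl_\bv$, independent of $\bw$. They are supported on the correspondence that refines a flag of type $\gamma$ to a complete flag.
\end{lemma}
\begin{proof}
For $\gl_c$, in our normalization, the invariant part of the Springer sheaf is the skyscraper sheaf at $0$. The sign part is the shifted constant sheaf on the nilpotent cone \cite[2.2--2.3]{BM}.

Let $P$ be the parabolic subgroup of type $\gamma$. The map $\E_\bv\to G_\bv\times^P\operatorname{Lie}P$ is a smooth base change of the Springer map of the Levi subgroup. So $e_\gamma$ cuts out the shifted constant sheaf of $\E_\gamma$ from the direct image along this map. The resulting inclusion and projection are classes on the fiber product of $\E_\bv$ and $\E_\gamma$ over $G_\bv\times^P\operatorname{Lie}P$, which is the refinement correspondence. Push them forward to $\gl_\bv$ and apply \eqref{eq:base}.
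\end{proof}

\subsection{Polynomial functors}
A \emph{species} is a family $M=(M_\bv)$ of finite-dimensional $\mathfrak S_\bv$-modules. For a family $\V=(\V_i)$ of superspaces, put
$$
M(\V)=\bigoplus_\bv\Bigl(\bigotimes_i\V_i^{\otimes v_i}\Bigr)\otimes_{\mathfrak S_\bv}M_\bv,
$$
where permutations act with the Koszul sign. The functor $M\mapsto M(\V)$ is exact. If all $\V_i=\C^N$ are even and $N\ge\max v_i$, then in degree $\bv$ it is an equivalence onto polynomial representations of $\prod_i\gl_N$, by Schur--Weyl duality. We write $M(\C^N)$ in this case.

We have $\V_i\otimes M(\V)=(T_iM)(\V)$, where $T_iM$ is induced from $\mathfrak S_\bv$ to $\mathfrak S_{\bv+i}$ and the new letter is placed first. Two further maps come from morphisms of species. One is the signed flip
$$
\tau:\V_j\otimes\V_i\otimes M(\V)\to\V_i\otimes\V_j\otimes M(\V).
$$
The other is the endomorphism $\Omega_i$ of $\V_i\otimes M(\V)$ given by the sum of the signed transpositions of the first factor with the other factors $\V_i$. In terms of the matrix units of $\gl(\V_i)$,
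\begin{equation}\label{eq:Omega}
\Omega_i(u_l\otimes m)=\sum_k(-1)^{p_kp_l}u_k\otimes E_{lk}m.
\end{equation}

Fix a linear functor $\mathcal F$ from semisimple perverse sheaves on $\M_0$ to finite-dimensional vector spaces. Let $M$ be the species $M_\bv=\mathcal F(K_\bv)$. Let $u_\gamma$ be the ordered tensor with $\gamma_{i,k}$ factors $u_{i,k}$. The Young subgroup acts on $u_\gamma$ by $\chi_\gamma$. So Lemma~\ref{lem:idem} gives an isomorphism
\begin{equation}\label{eq:ident}
\bigoplus_\gamma\mathcal F(K_\gamma)\xrightarrow{\ \sim\ }M(\V),\qquad z\longmapsto u_\gamma\otimes\mathsf I_\gamma z.
\end{equation}

\subsection{The even case}
Let $\mathsf f_i:K_\bv\to K_{\bv+i}$ and $\mathsf e_i:K_{\bv+i}\to K_\bv$ be the classes of the Hecke correspondence $\mathfrak P_{i,0}$ between the types $(0,1^{v_i})$ and $(1,1^{v_i})$ at $i$, with complete flags at the other vertices. Put $c_i(\bv)=w_i-v_i+\sum_ja_{ij}v_j$.

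\begin{proposition}\label{prop:natural}
There are morphisms of species $\Phi_i:T_iM\to M$ and $\Gamma_i:M\to T_iM$ with the following properties.
\begin{enumerate}
\item In each degree they correspond to $\pm\mathsf f_i$ and $\pm\mathsf e_i$ under Frobenius reciprocity. The signs do not depend on $\mathcal F$, and the first does not depend on $\bw$.
\item On $\V_j\otimes M(\V)_\bv$, for every family of superspaces $\V$,
\begin{equation}\label{eq:key}
\Gamma_i\Phi_j-(1\otimes\Phi_j)\,\tau\,(1\otimes\Gamma_i)=\delta_{ij}\bigl(c_i(\bv)-\Omega_i\bigr).
\end{equation}
\item One has $M=M^\circ\oplus\sum_i\im\Phi_i$, where $M^\circ=\bigcap_i\ker\Gamma_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\g_N$ be the Kac--Moody algebra for which all legs are even of length $N$. By Theorem~\ref{thm:Nak}(2), it acts on $M^N=\bigoplus_\gamma\mathcal F(K_\gamma)$, where $\gamma$ runs through the types for these legs. The inclusions $M^N\subset M^{N+1}$ are compatible with the actions. The legs give a subalgebra $\mathfrak l=\prod_i\gl_N$, in which $e_{i,k}=E_{k,k+1}$, $f_{i,k}=E_{k+1,k}$, and $E_{kk}$ acts by $\gamma_{i,k}$. So the part of $M^N$ of degree $\bv$ is a polynomial $\mathfrak l$-module.

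\emph{Step 1: the two actions of $\mathfrak S_\bv$ agree.} Let $N\ge\max v_i$. The weight space of weight $(1^{v_i})_i$ is $M_\bv$. Under Schur--Weyl duality, the reflection $s=s_k$ at the vertex $i$ acts on it by $f_{i,k}e_{i,k}-1$.

The Hecke correspondence involved is a smooth divisor $D\subset\M_\bv$. It is a $\mathbb P^1$-bundle over the variety $\M'$ in which the steps $(1,1)$ are replaced by $(2,0)$. Since $D\to\M'$ is smooth,
$$
f_{i,k}e_{i,k}=\pm[D\times_{\M'}D]=\pm[Z_s].
$$
The $\mathfrak{sl}_2$-relations give $(f_{i,k}e_{i,k})^2=2f_{i,k}e_{i,k}$ on this weight, whereas $[Z_s]^2=-2[Z_s]$. Hence $f_{i,k}e_{i,k}-1=-1-[Z_s]$, as claimed. We may thus identify $M^N$ with $M(\C^N)$ in all degrees with $\max v_i\le N$.

\emph{Step 2: the natural maps.} Under the adjoint action of $\mathfrak l$, the element $f_{i,0}$ is a highest weight vector of weight $\varepsilon_{i,1}$. By integrability it generates a copy of $\C^N$. Write $f_i(u)$ for its elements, with $f_i(u_1)=f_{i,0}$. Likewise $e_{i,0}$ generates the dual module, with dual basis $e_i^k$ and $e_i^1=e_{i,0}$.

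Let $c_i\in\mathfrak h$ correspond to $\beta_i$ under the form. It commutes with $\mathfrak l$ and acts in degree $\bv$ by $c_i(\bv)$. We have
\begin{equation}\label{eq:evenrel}
[e_i^k,f_j(u_l)]=\delta_{ij}(\delta_{kl}c_i-E_{lk}).
\end{equation}
Indeed, both sides are $\mathfrak l$-equivariant. They agree for $k=l=1$, and the tensor product of a lowest and a highest weight vector generates the tensor product of the two modules.

Define $\Phi_i(u\otimes m)=f_i(u)m$ and $\Gamma_i(m)=\sum_ku_k\otimes e_i^km$. These maps are $\mathfrak l$-equivariant. For large $N$ they therefore come from unique morphisms of species, which do not depend on $N$. By \eqref{eq:Omega}, the relation \eqref{eq:evenrel} is \eqref{eq:key} for $\V=\C^N$. So \eqref{eq:key} is an identity between morphisms of species, and it holds for every $\V$. This proves (2).

For (1), note that $u_2\otimes\dots\otimes u_{v_i+1}\otimes m$ is obtained from $u_1\otimes\dots\otimes u_{v_i}\otimes m$ by applying operators $f_{i,k}$, each of which replaces two steps $(1,0)$ by $(0,1)$. Their Hecke correspondences are diagonals. So they act by signs, which do not depend on $\bw$. On the types $(0,1^{v_i})$ and $(1,1^{v_i})$, the operators $f_{i,0}$ and $e_{i,0}$ are $\pm\mathsf f_i$ and $\pm\mathsf e_i$ by definition.

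\emph{Step 3: the splitting.} The module $M^N$ is integrable and lies in category $\mathcal O$. So it is a direct sum of irreducible highest weight modules \cite[Theorem~10.7]{Kac}. In each of them, the common kernel of the $\Gamma_i$ is the $\mathfrak l$-submodule generated by the highest weight vector. The images of the $\Phi_i$ span the remaining degrees. Hence (3) holds for $M(\C^N)$ with $N$ large, and therefore for $M$.
\end{proof}

\subsection{The Chevalley generators}
Return to the superspaces $\V_i$ of the given super quiver. Define operators $f_i(u)$ and $e_i^k$ on $M(\V)$ by
$$
f_i(u)m=\Phi_i(u\otimes m),\qquad\Gamma_i(m)=\sum_ku_k\otimes e_i^km.
$$
Apply \eqref{eq:key} to $u_l\otimes m$, and compare the coefficients of $u_k$ using \eqref{eq:Omega}. We obtain the supercommutator relation
\begin{equation}\label{eq:superrel}
[e_i^k,f_j(u_l)]=\delta_{ij}\bigl(\delta_{kl}c_i(\bv)-(-1)^{p_kp_l}E_{lk}\bigr)\qquad\text{on }M(\V)_\bv.
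\end{equation}
Let $\mathfrak h$ act on the summand $\gamma$ of \eqref{eq:ident} by $\wt(\gamma)$. With matrix units of $\gl(\V_i)$, set
\begin{equation}\label{eq:gens}
e_{i,0}=e_i^1,\quad f_{i,0}=f_i(u_1),\quad e_{i,k}=E_{k,k+1},\quad f_{i,k}=(-1)^{p_k}E_{k+1,k}\quad(k\ge1).
\end{equation}

\begin{proposition}\label{prop:gens}
These formulas make $M(\V)$ a $\widetilde\g$-module. On $\mathcal F(K_\gamma)$, each generator is induced by a nonzero integer multiple of
\begin{equation}\label{eq:cycles}
\mathsf P_{\gamma'}\mathsf e_i\mathsf I_\gamma,\qquad\mathsf P_{\gamma'}\mathsf f_i\mathsf I_\gamma\qquad\text{or}\qquad\mathsf P_{\gamma'}\mathsf I_\gamma,
\end{equation}
for $e_{i,0}$, $f_{i,0}$ and the remaining generators, respectively. Here $\gamma'$ is the target type. The integer does not depend on $\mathcal F$, and for the $f_j$ it does not depend on $\bw$.
\end{proposition}
\begin{proof}
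The generators have the right weights and parities. By \eqref{eq:superrel}, $[e_{i,0},f_{j,0}]$ vanishes for $i\ne j$. For $i=j$ it acts on the type $\gamma$ by
$$
c_i(\bv)-(-1)^{p_1}\gamma_1=(\wt(\gamma),\alpha_{i,0}).
$$
For $k\ge1$, the bracket $[e_{i,k},f_{i,k}]$ acts by $(-1)^{p_k}\gamma_k-(-1)^{p_{k+1}}\gamma_{k+1}=(\wt(\gamma),\alpha_{i,k})$. The other brackets $[e_j,f_{j'}]$ between leg generators vanish in $\prod_i\gl(\V_i)$.

The maps $\Phi_i$ and $\Gamma_i$ are even and commute with $\prod_j\gl(\V_j)$. For $k\ge1$ we have $E_{k,k+1}u_1=0$, and the image of $E_{k+1,k}$ has no $u_1$-component. Hence $[e_{j,k},f_{i,0}]=0$ and $[e_{i,0},f_{j,k}]=0$. This proves the first assertion.

Now let $m\in e_\gamma M_\bv$. The element $E_{k+1,k}(u_\gamma\otimes m)$ is a sum of $\gamma_k$ terms, one for each factor $u_k$. These terms are equal, because the Young subgroup acts on both $u_\gamma$ and $m$ by $\chi_\gamma$. The term for the last factor is $\pm u_{\gamma'}\otimes m$, so the sum is $\pm\gamma_k\,u_{\gamma'}\otimes e_{\gamma'}m$.

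The same argument applies to $E_{k,k+1}$. By Proposition~\ref{prop:natural}(1), it also gives $e_{i,0}(u_\gamma\otimes m)=\pm\gamma_1\,u_{\gamma'}\otimes\mathsf e_im$. Finally, $f_{i,0}(u_\gamma\otimes m)=\pm u_{\gamma'}\otimes\mathsf f_im$. Translating through \eqref{eq:ident} gives \eqref{eq:cycles}.
\end{proof}

\section{Highest weight representations}\label{sec:hw}

\subsection{Complete reducibility}
By \cite{Ser,BR}, the $\gl_{m|n}$-module $S^\kappa(\C^{m|n})$ is nonzero exactly when $\kappa_{m+1}\le n$. The nonzero ones are irreducible and pairwise nonisomorphic.

\begin{proposition}\label{prop:cr}
The module $M(\V)$ is a direct sum of irreducible highest weight $\widetilde\g$-modules. They are generated by the irreducible $\prod_i\gl(\V_i)$-summands of $M^\circ(\V)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:natural}(3) and exactness,
$$
M(\V)=M^\circ(\V)\oplus\sum_i\im\Phi_i,
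$$
and $M^\circ(\V)$ is the common kernel of the $e_i^k$. It is a direct sum of modules $\bigotimes_iS^{\kappa^i}(\V_i)$. By equivariance, all $e_i^k$ and $f_i(u_k)$ are iterated brackets of the generators \eqref{eq:gens}.

Let $S$ be a nonzero summand of $M^\circ(\V)$ of this form. Let $L$ be spanned by the products of operators $f_i(u)$ applied to $S$. By equivariance and \eqref{eq:superrel}, $L$ is a submodule. It equals $S$ in its lowest degree and lies in $\sum_i\im\Phi_i$ in all other degrees.

A nonzero submodule of $L$ is graded by $\bv$. Its part of least total degree is killed by all $e_i^k$, so it lies in $M^\circ(\V)\cap L=S$. Hence $L$ is irreducible. A highest weight vector of $S$ is one of $L$. Induction on $|\bv|$ shows that the modules $L$ span $M(\V)$.
\end{proof}

\begin{theorem}\label{thm:action}
Part (3) of Theorem~\ref{A} holds.
\end{theorem}
\begin{proof}
Send the generators to the multiples of the classes \eqref{eq:cycles} found in Proposition~\ref{prop:gens}. By Lemma~\ref{lem:idem}, these are supported on the Hecke correspondences and their transposes.

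A morphism of semisimple perverse sheaves is zero if it is killed by every functor $\mathcal F=\Hom(\mathcal P,-)$ with $\mathcal P$ simple. So Proposition~\ref{prop:gens} gives a homomorphism $U(\widetilde\g)\to\mathbb S$. Every irreducible highest weight $\widetilde\g$-module is a $\g$-module. By Proposition~\ref{prop:cr}, the homomorphism therefore factors through $U(\g)$.
\end{proof}

\subsection{Relevant fibers}
\begin{theorem}\label{thm:fibers}
Theorem~\ref{B} and part (4) of Theorem~\ref{A} hold.
\end{theorem}
\begin{proof}
Take $\mathcal F=H^{o_x}i_x^!$. By \eqref{eq:Hom} and \eqref{eq:ident}, $L_x=M(\V)$. For large $N$, the module $M^N$ is irreducible of highest weight $\wt(\nu)$ by Theorem~\ref{thm:Nak}(3). Hence $M^\circ$ is the irreducible species with $M^\circ(\V)=\bigotimes_iS^{\nu^i}(\V_i)$. Proposition~\ref{prop:cr} now shows that $L_x$ is irreducible when this tensor product is nonzero, and is zero otherwise. For $x=0$, the count of components follows from Proposition~\ref{prop:lagr}.

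Suppose that the super quiver is classical. Since $e_\gamma=e_{\hat\gamma}e_\gamma$, the sheaf $K_\gamma$ is a summand of $K_{\hat\gamma}$. The variety $\M_{\hat\gamma}$ is a Nakajima variety of finite type. By Theorem~\ref{thm:Nak}(4),
$$
\mathbb S_{\gamma,\gamma'}=\bigoplus_x\Hom\bigl(1_{\gamma'}L_x,1_\gamma L_x\bigr),
$$
where $x$ runs through representatives of finitely many regular strata. A regular stratum is determined by $\nu$. So the nonzero modules $L_x$ that occur are pairwise nonisomorphic and irreducible, with scalar endomorphisms. The Jacobson density theorem finishes the proof.
\end{proof}

\begin{remark}
For large $N$, write the character of $M^N$ in degree $\bv$ as $\sum_\kappa c_\kappa\prod_is_{\kappa^i}$. The $c_\kappa$ are determined by the Weyl--Kac formula. The character of $L_x$ is obtained by replacing each Schur polynomial by a hook Schur polynomial. Character formulas of this kind are known from super duality \cite{CKW}. Theorem~\ref{B} shows that their coefficients count irreducible components.
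\end{remark}

\section{The negative half}\label{sec:half}

\subsection{Nilpotent varieties}
A stable triple maps to $0\in\M_0$ if and only if $B$ is nilpotent and $a=0$. Indeed, if all paths from $W$ to $W$ vanish, then the subrepresentation generated by $\im a$ lies in $\ker b$ and so is zero. The vanishing of all traces of cycles is equivalent to the nilpotency of $B$.

For nilpotent $B$, stability means that $b$ is injective on the socle. Therefore $\La_\gamma$ is the free quotient by $G_\bv$ of an open subset of $\Lambda_\gamma\times\Hom(V,W)$. Its components correspond to those components $C$ of $\Lambda_\gamma$ whose general member has socle of dimension vector at most $\bw$. The component corresponding to $C$ has dimension $\dim C+\bv\cdot\bw-\dim G_\bv$.

For $\bw\ge\bv$ every $C$ occurs. So Proposition~\ref{prop:lagr} gives Theorem~\ref{C}(1).

\subsection{Change of framing}
Let $W'=W\oplus U$ with $\dim U=\bu$, and use primes for the objects attached to $W'$. Define
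$$
\rho:H^{\BM}_{d'_\gamma}(\La'_\gamma)\longrightarrow H^{\BM}_{d_\gamma}(\La_\gamma)
$$
by sending the class of the component attached to $C$ to the class of the component attached to $C$, or to zero if there is none. For ordinary quivers, results of the following kind are known; compare \cite{FL}.

\begin{lemma}\label{lem:framing}
The map $\rho$ commutes with all the $f_j$.
\end{lemma}
\begin{proof}
Let $\circ$ denote the open locus where stability already holds for the component $b_W$ of $b$. Then $\La_\gamma^{\prime\circ}$ is a vector bundle over $\La_\gamma$ with fiber $\Hom(V,U)$. The map $\rho$ is restriction to $\La_\gamma^{\prime\circ}$ followed by the inverse of pullback along this bundle. Both operations take place over $[\gl_\bv/G_\bv]$. So they commute with $\mathsf I_\gamma$ and $\mathsf P_\gamma$, which come from morphisms of sheaves on that stack. By Proposition~\ref{prop:gens}, it remains to treat $\mathsf f_i$.

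Write $\M=\M_\bv$ and $\M_+=\M_{\bv+i}$, and put $\bv_+=\bv+i$. Let $q:\mathfrak P\to\M$ and $q_+:\mathfrak P\to\M_+$ be the projections of the Hecke correspondence. These varieties are smooth, and $\mathsf f_i=q_{+*}q^!$, where $q^!$ is the refined Gysin map.

Put $\mathfrak P^{\prime\circ}=q_+^{\prime-1}(\M_+^{\prime\circ})$. Then $q'$ maps $\mathfrak P^{\prime\circ}$ into $\M^{\prime\circ}$, since a subrepresentation of a stable representation is stable. So we may restrict everything to the loci $\circ$.

Let $Y\subset\M^{\prime\circ}$ be the locus where $a|_U=0$, and define $Y_+$ in the same way. Then $Y$ contains $\La^{\prime\circ}$ and has codimension $\bu\cdot\bv$. It is a vector bundle $p:Y\to\M$ with fiber $\Hom(V,U)$.

Inside $\mathfrak P^{\prime\circ}$, the scheme $\widetilde Y=q^{\prime-1}(Y)=q_+^{\prime-1}(Y_+)$ is the vector bundle $\tilde p:\widetilde Y\to\mathfrak P$ with fiber $\Hom(V_+,U)$. Since $\dim\mathfrak P'=\dim\mathfrak P+\bu\cdot(\bv+\bv_+)$, it is smooth of codimension $\bu\cdot\bv$. Hence $q'$ is transverse to $Y$. Functoriality of Gysin maps gives
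$$
q^{\prime!}p^*z=\tilde p^*q^!z\qquad\text{for }z\in H^{\BM}_*(\La).
$$
Finally, $\widetilde Y=\mathfrak P\times_{\M_+}Y_+$. So base change gives $q'_{+*}\tilde p^*=p_+^*q_{+*}$, and the lemma follows.
\end{proof}

\subsection{The basis}
\begin{proof}[Proof of Theorem~\ref{C}(2)]
For $k\ge1$ we have $(\lambda_\bw,\alpha_{i,k})=0$. So $f_{i,k}$ sends the highest weight vector of the Verma module to a singular vector. Hence $\mathbb U$ is the underlying $U(\mathfrak n^-)$-module of a highest weight $\g$-module of highest weight $\lambda_\bw$, and it surjects onto $L(\lambda_\bw)$.

Fix a weight $-\eta$ of $\mathbb U$. We claim that this surjection is bijective in weight $\lambda_\bw-\eta$ when all $w_i$ are large. If not, its kernel contains a singular vector of weight $\lambda_\bw-\eta'$ with $0<\eta'\le\eta$. The Casimir operator of $\g$ \cite[Section~1]{GK} then gives
$$
2(\lambda_\bw+\varrho,\eta')=(\eta',\eta'),
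$$
where $\varrho$ is a Weyl vector. Since $-\eta'$ is a nonzero weight of $\mathbb U$, some $\alpha_{i,0}$ occurs in $\eta'$. Thus $(\lambda_\bw,\eta')\ge\min_iw_i$. There are only finitely many possible $\eta'$, so the equation fails for large $\bw$. This proves the claim.

For large $\bw$, Theorem~\ref{B} now identifies the weight space of $\mathbb U$ attached to $\gamma$ with $H^{\BM}_{d_\gamma}(\La_\gamma)$. The latter has a basis indexed by the components $C$ of $\Lambda_\gamma$ of dimension $\delta_\gamma$. Let $\{b_C\}$ be the corresponding basis of $\mathbb U$.

By Lemma~\ref{lem:framing}, $\rho$ is a homomorphism of $U(\mathfrak n^-)$-modules preserving the highest weight vector. So it commutes with the two surjections from $\mathbb U$. Consequently $b_C$ does not depend on the large framing chosen. For an arbitrary $\bw$, its image in $L(\lambda_\bw)$ is as stated.
\end{proof}

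\begin{example}
Let $Q$ have type $A_2$, with vertex $1$ even and vertex $2$ odd, so that $\g$ has type $\mathfrak{sl}_{2|1}$. Let $v_1\ge1$. The variety $\Lambda_\bv$ consists of the pairs $B:V_1\to V_2$ and $\bar B:V_2\to V_1$ with $\bar BB=0$, and $\delta_\bv=v_1v_2+\binom{v_2}2$.

Each component of $\Lambda_\bv$ is obtained by choosing a subspace of $V_2$, of some dimension $r$, that contains $\im B$ and is contained in $\ker\bar B$. It has dimension at most $v_1v_2+r(v_2-r)$. For $v_2=0,1,2$, the numbers of components of dimension $\delta_\bv$ are $1,2,1$, and for $v_2\ge3$ there are none. These are the dimensions of the weight spaces of $U(\mathfrak n^-)\simeq\C[f_1]\otimes\bigwedge(\C^2)$.
\end{example}

\section{Generalized Steinberg varieties}\label{sec:DR}

We keep the notation of Theorem~\ref{D}. The spaces $\E_s$ need not be rationally smooth, so we use intersection complexes in place of constant sheaves. The argument is in the spirit of \cite[Section~3]{BM}.

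\begin{proof}[Proof of Theorem~\ref{D}]
Let $K_s$ be the direct image of $\IC(\E_s)$ on $\operatorname{Lie}G$. It is the parabolic induction of $\IC(\overline{\mathcal O}_s)$. The idempotent $\phi_s$ cuts out $\IC(\overline{\mathcal O}_s)$ from the Springer sheaf of the Levi subgroup. Induction is transitive and compatible with the Weyl group actions \cite[Section~2]{BM}. So $\phi_s$ cuts out $K_s$ from the Springer sheaf of $G$, whose endomorphism algebra is $\Q\mathcal W$. Hence
$$
\Hom(K_2,K_1)\simeq\phi_1\,\Q\mathcal W\,\phi_2.
$$
On the other hand, $K_1$ is self-dual. Verdier duality and proper base change give
$$
\Hom(K_2,K_1)\simeq H^0_c(X,\mathcal A)^*,\qquad\mathcal A=\bigl(\IC(\E_1)\boxtimes\IC(\E_2)\bigr)\big|_X.
$$

Stratify $\E_s$ by the smooth varieties $G\times^{P_s}(\mathcal O'_s+\mathfrak n_s)$, where $\mathcal O'_s\subset\overline{\mathcal O}_s$ is an orbit. Their dimensions $r_s=\dim\mathcal O'_s+2\dim\mathfrak n_s$ are even. By \cite[Corollary~2.6]{DR04}, the part $X'$ of $X$ lying over a pair of strata has dimension at most $(r_1+r_2)/2$.

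The stalks of $\IC(\overline{\mathcal O}_s)$ are summands of the cohomology of Springer fibers, shifted by an even integer. So they vanish in odd degrees \cite{DLP}. Combined with the support condition, this shows that the stalks of $\IC(\E_s)$ lie in degrees at most $-r_s-2$ on every stratum other than the open one.

Let $X^\circ$ be the part of $X$ over the two open strata. On every other part $X'$, the stalks of $\mathcal A$ lie in degrees at most $-r_1-r_2-2$. Therefore $H^k_c(X',\mathcal A)=0$ for $k\ge-1$, and so
$$
H^0_c(X,\mathcal A)\simeq H^0_c(X^\circ,\mathcal A)=H^{2D}_c(X^\circ;\Q),\qquad2D=\dim\E_1+\dim\E_2.
$$
The dual of this space is $H^{\BM}_{2D}(X^\circ;\Q)$. The dimension estimate also gives $\dim(X\setminus X^\circ)\le D-1$. Hence this group equals $H^{\BM}_{2D}(X;\Q)$, which completes the proof.
\end{proof}

\begin{thebibliography}{CLW}
\bibitem[BR]{BR} A.~Berele, A.~Regev, \emph{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. 64 (1987).
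\bibitem[BM]{BM} W.~Borho, R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque 101--102 (1983).
\bibitem[CKW]{CKW} S.-J.~Cheng, J.-H.~Kwon, W.~Wang, \emph{Irreducible characters of Kac--Moody Lie superalgebras}, Proc. London Math. Soc. 110 (2015).
\bibitem[CLW]{CLW} S.-J.~Cheng, N.~Lam, W.~Wang, \emph{Super duality and irreducible characters of ortho-symplectic Lie superalgebras}, Invent. Math. 183 (2011).
\bibitem[CG]{CG} N.~Chriss, V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[CHW]{CHW} S.~Clark, D.~Hill, W.~Wang, \emph{Quantum shuffles and quantum supergroups of basic type}, Quantum Topol. 7 (2016).
\bibitem[DLP]{DLP} C.~De Concini, G.~Lusztig, C.~Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).
\bibitem[DR04]{DR04} J.~M.~Douglass, G.~R\"ohrle, \emph{The geometry of generalized Steinberg varieties}, Adv. Math. 187 (2004).
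\bibitem[DR08]{DR08} J.~M.~Douglass, G.~R\"ohrle, \emph{Homology of generalized Steinberg varieties and Weyl group invariants}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem[DR09]{DR09} J.~M.~Douglass, G.~R\"ohrle, \emph{The Steinberg variety and representations of reductive groups}, J. Algebra 321 (2009).
\bibitem[DG]{DG} J.~Du, H.~Gu, \emph{Canonical bases for the quantum supergroups $\mathbf U(\gl_{m|n})$}, Math. Z. 281 (2015).
\bibitem[FL]{FL} J.~Fang, Y.~Lan, \emph{Lusztig sheaves, characteristic cycles and the Borel--Moore homology of Nakajima's quiver varieties}, arXiv:2501.12047.
\bibitem[Gin]{Gin} V.~Ginzburg, \emph{Lagrangian construction of the enveloping algebra $U(\mathfrak{sl}_n)$}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[GK]{GK} M.~Gorelik, V.~Kac, \emph{Characters of (relatively) integrable modules over affine Lie superalgebras}, Japan. J. Math. 10 (2015).
\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.
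\bibitem[KS]{KS} M.~Kashiwara, Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).
\bibitem[Let]{Let} E.~Letellier, \emph{Quiver varieties and the character ring of general linear groups over finite fields}, J. Eur. Math. Soc. 15 (2013).
\bibitem[Lus91]{Lus91} G.~Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).
\bibitem[Lus98]{Lus98} G.~Lusztig, \emph{On quiver varieties}, Adv. Math. 136 (1998).
\bibitem[Lus00]{Lus00} G.~Lusztig, \emph{Semicanonical bases arising from enveloping algebras}, Adv. Math. 151 (2000).
\bibitem[N94]{N94} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994).
\bibitem[N98]{N98} H.~Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. 91 (1998).
\bibitem[N01]{N01} H.~Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. 14 (2001).
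\bibitem[N09]{N09} H.~Nakajima, \emph{Quiver varieties and branching}, SIGMA 5 (2009).
\bibitem[RR]{RR} R.~Rim\'anyi, L.~Rozansky, \emph{New quiver-like varieties and Lie superalgebras}, Comm. Math. Phys. 400 (2023).
\bibitem[Ser]{Ser} A.~Sergeev, \emph{The tensor algebra of the identity representation as a module over the Lie superalgebras $\gl(n,m)$ and $Q(n)$}, Mat. Sb. 123 (1984).
\bibitem[Var]{Var} M.~Varagnolo, \emph{Quiver varieties and Yangians}, Lett. Math. Phys. 53 (2000).
\bibitem[VV]{VV} M.~Varagnolo, E.~Vasserot, \emph{K-theoretic Hall algebras, quantum groups and super quantum groups}, Selecta Math. 28 (2022).
\bibitem[Yang]{Yang} Y.~Yang, \emph{Lagrangian construction of the enveloping superalgebra $U(\gl_{m|n})$}, arXiv:2611.28832.
\end{thebibliography}
\end{document}
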